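\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{corollary}[theorem]{\indent Corollary}
\newtheorem{definition}{\indent Definition}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}

\title{On Sparse-Graph Codes Beyond the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear codes are constructed which exceed the Gilbert--Varshamov (GV) bound by a constant and whose Tanner graphs have maximum degree $n^{o(1)}$, where $n$ is the block length. Over a fixed field of size $q=s^4$, the rate $R$ and relative distance $\delta$ satisfy $R+\delta\ge 1-1/(s-1)-\varepsilon$, which improves on the GV bound for every prime power $s\ge19$. Every row and every column of the parity-check matrix has weight at most $\exp((\log n)^{1/2+o(1)})$, and no symbol is punctured. The codes are constructed deterministically in polynomial time, encoded in $O(n\log n)$ operations, and decoded in polynomial time up to half the designed distance. In particular, sparse-graph codes can come within $\varepsilon$ of the Singleton bound over alphabets of size $O(\varepsilon^{-4})$, whereas codes on the GV bound need size $2^{\Omega(1/\varepsilon)}$. Finally, the existence result is extended to every odd square $q\ge71^2$.
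\end{abstract}

\section{Introduction}

Low-density parity-check (LDPC) codes were introduced by Gallager \cite{Gallager}. He computed the growth rate of their average weight distribution and deduced that regular ensembles with variable node degree at least $3$ have linear minimum distance. As the degrees increase, the guaranteed distance approaches the Gilbert--Varshamov (GV) bound from below. Tanner \cite{Tanner} placed these codes in a wider class, in which the nodes of a bipartite graph carry arbitrary linear codes.

The distance of this wider class has been studied mainly by Gallager's method. Irregular LDPC ensembles were treated in \cite{DRU}. For doubly-generalized LDPC (D-GLDPC) ensembles, where both variable nodes (VNs) and check nodes (CNs) carry general linear codes, Flanagan, Paolini, Chiani and Fossorier \cite{FPCF} determined when the growth rate is negative near the origin. Barg and Z\'emor \cite{BZ} showed that certain ensembles with long component codes reach the GV bound. The same bound is approached by nonbinary LDPC ensembles \cite{BB,MRRSW} and, by recent work, by quantum LDPC ensembles \cite{MSTW}. The expander constructions of \cite{AEL,GI} come within $\varepsilon$ of the Singleton bound, but over alphabets of size at least exponential in $1/\varepsilon$. In short, these results say that a sparse graph can be as good as a random linear code.

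Random linear codes, however, are not optimal. Tsfasman, Vl\u{a}du\c{t} and Zink \cite{TVZ} proved that algebraic-geometry (AG) codes exceed the GV bound over every field of square size $q\ge49$. The usual parity-check matrices of these codes are dense. AG codes with some short checks are known \cite{BTV}, but their distance rests on further dense checks. It is therefore natural to ask whether a code defined \emph{entirely} by sparse checks can be better than a random linear code. We know of no earlier family, over any fixed alphabet, that exceeds the GV bound by a constant and is defined by checks of weight $n^{o(1)}$, or even $n^{1-c}$ with $c>0$.

In this paper such families are constructed. Their Tanner graphs have all degrees at most $\exp((\log n)^{1/2+o(1)})$. The starting point is an AG code on an exponentially large abelian cover of a curve of logarithmic genus. This code has a D-GLDPC structure, with short CNs and with long VNs that perform a Fourier transform. It is then shown that appending $o(n)$ symbols to the codeword allows the long VNs to be replaced by sparse equations.

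The ingredients have the following origins. Couveignes and Gasnier \cite{CG} used large abelian covers of a small curve, together with a quadratic extension of the constant field, to obtain codes beyond the GV bound with quasi-linear encoding; see \cite{NW} for earlier work on fast encoding. Our explicit cover is a Kummer variant of theirs. Removing a few wires from a linear circuit to make it sparse is an idea of Valiant \cite{Valiant}. Alman and Williams \cite{AW} proved that the Walsh--Hadamard matrix is a sparse matrix plus a matrix of low rank, and Alman \cite{Alman} treated Kronecker products by discarding atypical Hamming weights. Lemma~\ref{lem:fourier} below is a circuit version of that argument. The additional point needed for codes is that the low-rank part must itself be described by sparse equations. A low-rank change to the checks cannot simply be ignored, as explained in Section~\ref{sec:discussion}.

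The paper is organized as follows. Section~\ref{sec:codes} defines the class of codes used. Section~\ref{sec:notation} fixes notation and states the known results that are needed. Section~\ref{sec:main} gives the main result and its corollaries, Section~\ref{sec:proof} proves it, and Section~\ref{sec:conclusion} concludes the paper. Appendix~\ref{app:small} treats smaller alphabets.

\section{Group-Invariant Codes and Their Tanner Graphs}
\label{sec:codes}

\begin{definition}
A linear code $\cC\subseteq\F_q^n$ is \emph{$W$-sparse} if it is the kernel of a matrix having at most $W$ nonzero entries in each row and in each column. Equivalently, it has a Tanner graph with repetition VNs, single parity-check CNs, edge labels in $\F_q^*$ and maximum degree at most $W$.
\end{definition}
\medskip

Let $r$ be a prime dividing $q-1$, and let $\omega\in\F_q$ have order $r$. Put $\Gamma=(\Z/r\Z)^m$, and identify its elements with the strings in $\{0,\dots,r-1\}^m$. A word of length $Nr^m$ is written $c=(c_1,\dots,c_N)$, where each \emph{block} $c_i$ is a function from $\Gamma$ to $\F_q$. The Fourier transform of a block is
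\begin{equation}
\hat c_i(\chi)=\sum_{\gamma\in\Gamma}\omega^{\chi\cdot\gamma}c_i(\gamma),\qquad\chi\in\Gamma .
\end{equation}
It is invertible because $r\ne0$ in $\F_q$. We write $\hat c(\chi)=(\hat c_1(\chi),\dots,\hat c_N(\chi))\in\F_q^N$.

\medskip
\begin{definition}
A linear code $\cA$ of length $Nr^m$ is \emph{$\Gamma$-invariant} if, for every $c\in\cA$ and $\gamma\in\Gamma$, it contains the word $c(\cdot+\gamma)$ obtained by translating all blocks by $\gamma$. Its \emph{component codes} are $\cB_\chi=\{\hat c(\chi):c\in\cA\}\subseteq\F_q^N$.
\end{definition}
\medskip

If $c\in\cA$, then $\cA$ contains $r^{-m}\sum_\gamma\omega^{\chi\cdot\gamma}c(\cdot+\gamma)$. The transform of this word equals $\hat c(\chi)$ at $\chi$ and vanishes elsewhere. Adding words of this kind gives the standard decomposition
\begin{equation}
\cA=\{c\;:\;\hat c(\chi)\in\cB_\chi\text{ for all }\chi\in\Gamma\}.
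\label{eq:decomposition}
\end{equation}
Thus $\cA$ has the structure of a D-GLDPC code on a complete bipartite graph. There are $N$ VNs of length $r^m$ and rate one, whose generator matrix is the Fourier matrix. There are $r^m$ CNs of length $N$, which carry the codes $\cB_\chi$. In the main construction $N=O(m)$, so the CNs have logarithmic length and only the VNs are long.

\section{Further Definitions and Notation}
\label{section:further}\label{sec:notation}

Logarithms without a base are natural. For $0<\delta<1-1/q$, the GV rate is
\[
R_{\rm GV}(\delta)=1-\delta\log_q(q-1)+\delta\log_q\delta+(1-\delta)\log_q(1-\delta).
\]
Its gap to the Singleton bound is largest at $\delta_q=(q-1)/(2q-1)$, where
\begin{equation}
1-\delta_q-R_{\rm GV}(\delta_q)=\log_q(2-1/q).
\label{eq:gvgap}
\end{equation}

We use the language of function fields as in \cite{Stichtenoth}. The genus of $K$ is $g(K)$. The divisor of a function $f$ is $(f)$, and $\cL(G)=\{f:(f)+G\ge0\}\cup\{0\}$. For an extension $K/K_0$, the pullback of a divisor $A$ of $K_0$ is $\operatorname{Con}A$. Besides the Riemann--Roch theorem, the Hurwitz formula and Kummer theory, the following results are used.

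\begin{itemize}
\item[(F1)] (Garcia and Stichtenoth \cite{GS}.) For every prime power $s$ and every $i\ge1$, there is an explicit function field $E_i$ over $\F_{s^2}$ with genus at most $s^i$ and with at least $s^i(s-1)$ rational places. It has degree $s^{i-1}$ over a rational function field.

\item[(F2)] (Weil; see \cite[Ch.~5]{Stichtenoth}.) A function field of genus $g$ over $\F_{s^2}$ has at most $(s+1)^{2g}$ divisor classes of degree zero.

\item[(F3)] (Hess \cite{Hess}.) Over a fixed finite field, a basis of $\cL(A)$ can be computed in time polynomial in the size of a defining equation of the function field and in the degrees of the positive and negative parts of $A$.

\item[(F4)] (Feng and Rao \cite{FR}, Duursma \cite{Duursma}.) Let an AG code be obtained by evaluating $\cL(G)$ at $n_0$ rational places, and suppose that one further rational place exists. Then any pattern of fewer than $(n_0-\deg G)/2$ errors can be corrected in polynomial time, using precomputed tables of polynomial size.
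\end{itemize}

\section{Minimum Distance of Sparse-Graph Codes}
\label{sec:main}

The main result is the following.

\medskip
\begin{theorem}\label{thm:main}
Let $s\ge3$ be a prime power and let $q=s^4$. Fix $0<\delta<1-1/(s-1)$ and $\varepsilon>0$. For infinitely many $n$ there is a linear code $\cC\subseteq\F_q^n$ with the following properties.
\begin{enumerate}
\item The minimum distance of $\cC$ is at least $\delta n$, and its rate satisfies
\begin{equation}
R\ge1-\delta-\frac1{s-1}-\varepsilon .
\label{eq:rate}
\end{equation}
\item The code $\cC$ is $W$-sparse, with
\begin{equation}
W=\exp\Big(O\big((\log n)^{1/2}(\log\log n)^{3/2}\big)\Big).
\label{eq:W}
\end{equation}
\item Its sparse parity-check matrix is constructed deterministically in time polynomial in $n$.
\item Given precomputed tables of polynomial size, $\cC$ is encoded in $O(n\log n)$ field operations, and any pattern of fewer than $\delta n/2$ errors is corrected in polynomial time.
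\end{enumerate}
The implied constants, and the exponent in the construction time, depend only on $s$ and $\varepsilon$.
\end{theorem}
\medskip

The proof is given in Section~\ref{sec:proof}. We first record two consequences.

\medskip
\begin{corollary}\label{cor:gv}
Let $q=s^4$, where $s\ge19$ is a prime power. There are a constant $\kappa>0$ and an open interval containing $\delta_q$ such that, for every $\delta$ in this interval, there are $n^{o(1)}$-sparse codes of unbounded length with relative distance at least $\delta$ and rate at least $R_{\rm GV}(\delta)+\kappa$.
\end{corollary}
\medskip
\begin{IEEEproof}
The function $4\log s/(s-1)$ is decreasing, and at $s=19$ it is less than $0.66$. Since $\log(2-1/q)>0.69$, we have $1/(s-1)<\log_q(2-1/q)$. Compare \eqref{eq:rate} with \eqref{eq:gvgap}, take $\varepsilon$ small, and use continuity in $\delta$.
\end{IEEEproof}
\medskip

For example, the rates at $\delta=1/2$ are as follows.
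\begin{center}
\begin{tabular}{c|ccc}
$q$ & $19^4$ & $2^{20}$ & $2^{32}$\\ \hline
GV bound & $0.441$ & $0.450$ & $0.469$\\
Theorem~\ref{thm:main}, as $\varepsilon\to0$ & $0.444$ & $0.468$ & $0.496$
\end{tabular}
\end{center}

\medskip
\begin{corollary}
Let $0<\varepsilon<1$ and $0<\delta<1-\varepsilon$. Over a field of characteristic $2$ and size $O(\varepsilon^{-4})$, there are $n^{o(1)}$-sparse codes of unbounded length with relative distance at least $\delta$ and rate at least $1-\delta-\varepsilon$.
\end{corollary}
\medskip
\begin{IEEEproof}
Let $s$ be the least power of $2$ exceeding $1+2/\varepsilon$, and apply Theorem~\ref{thm:main} with $\varepsilon/2$.
\end{IEEEproof}
\medskip

For fixed $\delta$, the gap between the GV and Singleton bounds is $\Theta(1/\log q)$. The corollary therefore reduces the alphabet size from exponential to polynomial in $1/\varepsilon$.

\subsection{Discussion}
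\label{sec:discussion}

A code that exceeds the GV bound does so in a fragile way. If its rate is $R_{\rm GV}(\delta)+\kappa$, an average coset contains $q^{\kappa n-o(n)}$ words of weight less than $\delta n$. The coset containing zero is therefore exceptional. Changing even a few checks brings other cosets into the code, and with them possibly exponentially many light words. For this reason it is not enough to know that the parity-check matrix of an AG code is sparse up to an error of low rank. The construction below keeps every constraint of the AG code exactly. The low-rank part is carried by additional symbols, which are transmitted and counted in the block length.

Theorem~\ref{thm:main} has three limitations. The degrees grow with $n$, although more slowly than any power of $n$. The alphabet is fixed but not binary. The decoder is algebraic and does not pass messages on the sparse graph. In particular, we do not settle whether codes of \emph{bounded} degree can exceed the GV bound.

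\section{Proof of the Main Result}
\label{sec:proof}

The proof has four parts. The first two show that every $\Gamma$-invariant code with short CNs becomes sparse after a negligible extension. The last two supply an invariant code with the required distance.

\subsection{A sparse description of one variable node}

Let $m\ge2$, and define
\begin{equation}
\tau=(r-1)\sqrt{m\log m},\qquad V=(2m+1)(rm)^{4\tau+2}.
\end{equation}
For fixed $r$ we have
\begin{equation}
\log V=O\big(m^{1/2}(\log m)^{3/2}\big).
\label{eq:V}
\end{equation}
In this subsection, $c:\Gamma\to\F_q$ denotes a single block.

\medskip
\begin{lemma}\label{lem:fourier}
There are an integer $\nu\le4r^m/m$, auxiliary variables $z=(z_1,\dots,z_\nu)$, a system of $\nu$ homogeneous linear equations in $(c,z)$, and linear forms $\phi_\chi(c,z)$ for $\chi\in\Gamma$, with the following properties.
\begin{enumerate}
\item For every $c$, the system has a unique solution $z=z(c)$, and $\phi_\chi(c,z(c))=\hat c(\chi)$ for all $\chi$.
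\item Each equation and each form involves at most $V$ variables.
\item Each variable occurs in at most $V$ equations and in at most $V$ forms.
\end{enumerate}
The equations and forms can be written down in time $r^{O(m)}$, and $z(c)$ can be computed in $O(mr^m)$ field operations for fixed $r$.
\end{lemma}
\medskip
\begin{IEEEproof}
The leading principal minors of the matrix $\Phi=(\omega^{ab})_{0\le a,b<r}$ are Vandermonde determinants with distinct nodes, so they are nonzero. Hence $\Phi=\Lambda U$, with $\Lambda$ lower triangular and $U$ upper triangular. The Fourier matrix of $\Gamma$ is $\Phi^{\otimes m}=\Lambda^{\otimes m}U^{\otimes m}$.

For $x\in\Gamma$, let $x^{h\leftarrow b}$ be the string obtained by replacing the $h$th digit of $x$ by $b$. Put $w_0=c$, and for $1\le h\le m$ define
\begin{align}
w_h(x)&=\sum_{b\ge x_h}U_{x_h,b}\;w_{h-1}(x^{h\leftarrow b}),\label{eq:down}\\
w_{m+h}(x)&=\sum_{b\le x_h}\Lambda_{x_h,b}\;w_{m+h-1}(x^{h\leftarrow b}).\label{eq:up}
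\end{align}
Then $w_{2m}=\hat c$. We call the pair $(h,x)$, for $0\le h\le2m$, a \emph{wire} with \emph{level} $h$ and \emph{label} $x$. An arc is drawn to each wire from the wires on the right side of its defining equation. An arc changes at most one digit of the label. Let $\sigma(x)=\sum_hx_h$ be the digit sum, computed in the integers. If an arc changes the label, then it decreases $\sigma$ in \eqref{eq:down} and increases $\sigma$ in \eqref{eq:up}, in both cases by at least one.

Call a wire $(h,x)$ \emph{marked} if
\[
h\ge1\quad\text{and}\quad\big|\sigma(x)-m(r-1)/2\big|>\tau .
\]
By Hoeffding's inequality, the fraction of labels satisfying the second condition is at most
\[
2\exp\Big(-\frac{2\tau^2}{m(r-1)^2}\Big)=\frac2{m^2}.
\]
The number $\nu$ of marked wires is therefore at most $4r^m/m$. Introduce one auxiliary variable for each of them. The variables of the lemma now correspond to the wires which are marked or have level zero.

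For a wire of positive level, take the right side of its defining equation, and repeatedly substitute \eqref{eq:down} or \eqref{eq:up} for every unmarked wire of positive level that appears. This produces a linear form in variables of lower level, which we call the \emph{expansion} of the wire. For each marked wire, include the equation which sets its variable equal to its expansion. Let $\phi_\chi$ be the variable of $(2m,\chi)$ if that wire is marked, and its expansion otherwise. The system is triangular with respect to level. By induction on the level, its unique solution assigns the value $w_h(x)$ to each marked wire $(h,x)$. This proves the first property.

A variable occurs in the expansion of a wire only if there is a directed path from the former to the latter with all interior wires unmarked. The digit sums of the interior wires lie in an interval of length $2\tau$. Along the path, $\sigma$ is nonincreasing up to level $m$ and nondecreasing afterwards. Hence, among the arcs joining interior wires, at most $2\tau$ change the label up to level $m$, and at most $2\tau$ change it afterwards. The first and last arcs give at most two further changes. So the labels of the two end wires differ in at most $4\tau+2$ digits.

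At most $(rm)^{4\tau+2}$ labels are within this Hamming distance of a given label, and there are $2m+1$ levels. Each equation and each form is attached to its own wire, so this count gives both the second and the third property. The running times follow from \eqref{eq:down} and \eqref{eq:up}.
\end{IEEEproof}

\subsection{A sparse extension of an invariant code}

\begin{lemma}\label{lem:extension}
Let $\cA$ be any $\Gamma$-invariant code of length $Nr^m$, where $m\ge2$, and define
\begin{equation}
\cC=\big\{\big(c_1,\dots,c_N,\;z(c_1),\dots,z(c_N)\big)\;:\;c\in\cA\big\}.
\label{eq:C}
\end{equation}
Then $\cC$ has the same dimension as $\cA$, and its minimum distance is at least that of $\cA$. Its length $n$ satisfies
\begin{equation}
Nr^m\le n\le(1+4/m)Nr^m,
\label{eq:length}
\end{equation}
and it is $(N+1)V$-sparse. For fixed $r$, it can be encoded in $O(n(N+m))$ field operations.
\end{lemma}
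\medskip
\begin{IEEEproof}
The claims on dimension, distance and length follow from \eqref{eq:C} and the bound on $\nu$.

Denote the auxiliary symbols of block $i$ by $z^{(i)}$. Impose two kinds of checks.
\begin{itemize}
\item For each block $i$, impose the $\nu$ equations of Lemma~\ref{lem:fourier} on $(c_i,z^{(i)})$.
\item For each $\chi\in\Gamma$, choose a basis of $\cB_\chi^\perp$. For each vector $\beta$ in this basis, impose
\[
\sum_{i=1}^N\beta_i\,\phi_\chi(c_i,z^{(i)})=0 .
\]
\end{itemize}
The checks of the first kind hold exactly when $z^{(i)}=z(c_i)$ for all $i$. In that case, the checks of the second kind hold exactly when $\hat c(\chi)\in\cB_\chi$ for all $\chi$. By \eqref{eq:decomposition}, the solution set is $\cC$.

Each check involves at most $NV$ symbols. A symbol occurs in at most $V$ checks of the first kind. It also occurs in at most $V$ of the forms of its block, and each form is used in at most $N$ checks. Its degree is therefore at most $(N+1)V$.

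To encode, use generator matrices of the component codes to obtain one word of $\cB_\chi$ for each $\chi$. This takes $O(N^2r^m)$ operations. Then apply the inverse Fourier transform to each block and compute the $z(c_i)$, which takes $O(Nmr^m)$ operations.
\end{IEEEproof}

\subsection{Invariant codes from abelian covers}

\begin{lemma}\label{lem:cover}
Let $K/K_0$ be a Galois extension of function fields with constant field $\F_q$ and with group $\Gamma=(\Z/r\Z)^m$, where $m\ge2$. Suppose that $N+1\ge2$ rational places of $K_0$ split completely in $K$, and that $g(K)\le\theta Nr^m$. Let $\delta>0$ satisfy
\[
R_0:=1-\delta-\theta-\frac8m-\frac1N>0 .
\]
Then there is an $(N+1)V$-sparse code, of length $n$ as in \eqref{eq:length}, with rate at least $R_0$ and minimum distance at least $\delta n$. Given polynomial-size tables, any pattern of fewer than $\delta n/2$ errors can be corrected in polynomial time.
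\end{lemma}
\medskip
\begin{IEEEproof}
Let $P_0,\dots,P_N$ be the split places. Put
\[
a=\big\lfloor\big(1-\delta(1+4/m)\big)N\big\rfloor,\qquad G=\operatorname{Con}(aP_0).
\]
Then $0\le a<N$ and $\deg G=ar^m$. For $1\le i\le N$, fix a place $Q_i$ of $K$ above $P_i$. The places $\gamma Q_i$, for $\gamma\in\Gamma$, are rational and distinct. Let $\cA$ consist of the words
\[
c_i(\gamma)=f(\gamma Q_i),\qquad f\in\cL(G).
\]
The divisor $G$ is fixed by $\Gamma$. Hence $\Gamma$ acts on $\cL(G)$, and $\cA$ is $\Gamma$-invariant.

A nonzero $f\in\cL(G)$ vanishes at no more than $\deg G$ of the evaluation places. So the evaluation map is injective, and $\cA$ has minimum distance at least
\begin{equation}
(N-a)r^m\ge\delta(1+4/m)Nr^m .
\label{eq:distance}
\end{equation}
By the Riemann--Roch theorem,
\[
\frac{\dim\cA}{Nr^m}\ge\frac aN-\theta\ge1-\delta-\theta-\frac4m-\frac1N .
\]
Now apply Lemma~\ref{lem:extension}. The extension lowers the rate by at most $4/m$. By \eqref{eq:length} and \eqref{eq:distance}, the minimum distance is at least $\delta n$.

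To decode, discard the auxiliary symbols and apply (F4) to $\cA$. Any place above $P_0$ serves as the further rational place. By \eqref{eq:distance}, every pattern of fewer than $\delta n/2$ errors is corrected. The auxiliary symbols are then recomputed.
\end{IEEEproof}

\subsection{An explicit cover of exponential degree}

Put $\ell=s^2$, so that $q=\ell^2$. Let $r$ be the smallest prime dividing $\ell+1$. Then $r$ divides $q-1$.

Fix a constant $\eta\in(0,1/2)$, small enough that
\begin{equation}
\theta:=\frac{1+\eta}{s-1-2\eta}\le\frac1{s-1}+\frac\varepsilon2 .
\end{equation}
For a large integer $m$, let $i$ be the least integer with $s^i\ge m/\eta$. Let $E=E_i$ be the function field over $\F_\ell$ from (F1), and let $g_0\le s^i$ be its genus. Set
\[
N=s^i(s-1)-m-2 .
\]
Since $m+2\le2\eta s^i$ and $s^i<sm/\eta$, we have
\begin{equation}
g_0+m\le\theta N,\qquad N=\Theta(m),\qquad g_0=O(m).
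\label{eq:parameters}
\end{equation}
Choose distinct rational places $P_0,\dots,P_N$ and $S_0,\dots,S_m$ of $E$, and put $\Sigma=\{S_0,\dots,S_m\}$. Let $K_0=E\F_q$. This field also has genus $g_0$, and we keep the same names for the places of $K_0$ above the chosen ones.

\medskip
\begin{lemma}\label{lem:units}
There are functions $u_1,\dots,u_m\in E^*$, with divisors supported on $\Sigma$, whose classes in $K_0^*/(K_0^*)^r$ are linearly independent over $\F_r$. They have degree $2^{O(m)}$ and can be computed in time $2^{O(m)}$.
\end{lemma}
\medskip

This lemma is proved in Appendix~\ref{app:units}. Define
\begin{equation}
K=K_0(y_1,\dots,y_m),\qquad y_j^r=u_j .
\end{equation}
By Kummer theory, $K/K_0$ is Galois with group $(\Z/r\Z)^m$.

We first check the splitting condition. For $0\le k\le N$, the value $u_j(P_k)$ lies in $\F_\ell^*$. The norm map $x\mapsto x^{\ell+1}$ takes $\F_q^*$ onto $\F_\ell^*$, and $r$ divides $\ell+1$. Hence $u_j(P_k)$ is an $r$th power in $\F_q$, and $Y^r-u_j(P_k)$ has $r$ distinct roots in $\F_q$. It follows that $P_k$ splits completely in each $K_0(y_j)$, and therefore in $K$. In particular $K$ has a rational place, so its constant field is $\F_q$.

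Next we bound the genus. The extension is tame, and it is unramified outside the $m+1$ rational places of $\Sigma$. The Hurwitz formula gives
\[
2g(K)-2\le r^m\big(2g_0-2+m+1\big).
\]
By \eqref{eq:parameters},
\[
g(K)\le r^m(g_0+m)\le\theta Nr^m .
\]

We may assume that $\varepsilon<1-\delta-1/(s-1)$. Lemma~\ref{lem:cover} then applies for all large $m$, and yields a code with distance at least $\delta n$ and rate as in \eqref{eq:rate}. Since $N=\Theta(m)$, we have $m=\Theta(\log n)$. The bound $(N+1)V$ on the degrees, together with \eqref{eq:V}, gives \eqref{eq:W}. The encoding cost in Lemma~\ref{lem:extension} is $O(n\log n)$, and the decoder is that of Lemma~\ref{lem:cover}.

It remains to construct the parity-check matrix. For $\chi\in\{0,\dots,r-1\}^m$, write $y^\chi=\prod_jy_j^{\chi_j}$ and $u^\chi=\prod_ju_j^{\chi_j}$. The eigenspaces of $\Gamma$ on $K$ are the spaces $y^\chi K_0$, and the invariant space $\cL(G)$ is the direct sum of its intersections with them. For $f\in K_0^*$, we have $y^\chi f\in\cL(G)$ exactly when
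\[
(f)+\tfrac1r(u^\chi)+aP_0\ge0 .
\]
Since $(f)$ has integer coefficients, it follows that
\begin{equation}
\cL(G)=\bigoplus_\chi y^\chi\cdot\cL\Big(aP_0+\big\lfloor\tfrac1r(u^\chi)\big\rfloor\Big).
\label{eq:basis}
\end{equation}
Here the floor is taken coefficientwise, and the spaces on the right belong to the small field $K_0$.

By (F3) and Lemma~\ref{lem:units}, bases of all these spaces can be computed in time $2^{O(m)}$, which is polynomial in $n$. The places of $K$ above $P_k$ correspond to the choices of $r$th roots of $u_1(P_k),\dots,u_m(P_k)$. Evaluating \eqref{eq:basis} at these places gives a generator matrix of $\cA$. The component codes and the checks of Lemma~\ref{lem:extension} are then obtained by linear algebra. This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}
\label{sec:conclusion}

Over suitable fixed alphabets, codes whose Tanner graphs have degree $n^{o(1)}$ can be strictly better than random linear codes in rate and minimum distance. Such codes can be constructed, encoded and decoded efficiently. The GV bound, which sparse-graph ensembles approach as their degrees grow, is therefore not a limit for graphs of subpolynomial degree. Whether it is a limit for graphs of bounded degree remains open.

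\appendices

\section{Proof of Lemma~\ref{lem:units}}
\label{app:units}

The divisors of degree zero supported on $\Sigma$ form a free abelian group with basis $D_j=S_j-S_0$, $1\le j\le m$. Let $\mathcal P$ be the subgroup of those which are principal in $E$. By (F2) and \eqref{eq:parameters}, its index is at most
\[
h_0=(s+1)^{2g_0}=2^{O(m)} .
\]
In particular, $\mathcal P$ has rank $m$. Choose $u_1,\dots,u_m\in E^*$ whose divisors form a basis of $\mathcal P$.

Suppose that $\prod_ju_j^{\chi_j}=v^r$, with $\chi_j\in\Z$ and $v\in K_0^*$. Then
\[
\sum_j\chi_j\,(u_j)=rA,
\]
where $A$ is supported on $\Sigma$, has degree zero, and is principal in $K_0$. The dimension of $\cL(A)$ does not change under a constant field extension. A divisor of degree zero is principal exactly when this dimension is positive. Hence $A$ is principal in $E$, and so $A\in\mathcal P$. As the $(u_j)$ form a basis of $\mathcal P$, every $\chi_j$ is divisible by $r$. This proves independence.

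To compute such a basis, proceed for $j=1,\dots,m$. Find the least $t_j\ge1$ for which some divisor
\[
t_jD_j-\sum_{k<j}a_{jk}D_k,\qquad0\le a_{jk}<t_k,
\]
is principal. The product $t_1\cdots t_j$ is the order of the subgroup of the class group generated by $D_1,\dots,D_j$, so it is at most $h_0$. Exhaustive search therefore needs at most $mh_0$ tests in total, each on a divisor with coefficients at most $mh_0$ in absolute value. Each test, and the computation of the corresponding function, is carried out by (F3).

The $m$ divisors found lie in $\mathcal P$. They generate a subgroup of index $t_1\cdots t_m$, which is also the index of $\mathcal P$. Hence they form a basis. The total time is $2^{O(m)}$.

\section{Smaller Alphabets}
\label{app:small}

If an efficient construction is not required, the same method applies over smaller fields. The cover is now taken from a class field tower.

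\medskip
\begin{theorem}\label{thm:small}
Let $\ell\ge71$ be an odd prime power, and put
\[
q=\ell^2,\qquad t=\lfloor2\sqrt{\ell+1}\rfloor+3,\qquad\theta=\frac{t-3}{4(\ell-t)} .
\]
Fix $0<\delta<1-\theta$ and $\varepsilon>0$. For infinitely many $n$ there is an $\exp((\log n)^{1/2+o(1)})$-sparse code over $\F_q$ with minimum distance at least $\delta n$ and rate at least $1-\delta-\theta-\varepsilon$. Moreover, $\theta<\log_q(2-1/q)$, so these codes exceed the GV bound for $\delta$ near $\delta_q$ and small $\varepsilon$.
\end{theorem}
\medskip

Towers of this kind go back to Serre; see \cite{NX}. The observation that their groups have wide elementary abelian sections is due to Shalev; see \cite{Ershov}. We use the following standard facts.

\begin{itemize}
\item[(F5)] (Grothendieck \cite[Exp.~XIII]{SGA}.) Over an algebraically closed field of odd characteristic, consider the maximal pro-$2$ extension of the rational function field which is unramified outside $t+1$ places. Its Galois group is free pro-$2$ of rank $t$, and its inertia groups are procyclic.

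\item[(F6)] (Golod and Shafarevich; Jennings and Lazard; see \cite{Ershov,DDMS}.) Let $\cG$ be a pro-$2$ group with minimal number of generators $t$, presented on $t$ generators with at most $\rho$ relations. Let $\cG=\cG_1\supseteq\cG_2\supseteq\cdots$ be its Zassenhaus filtration, and put $b_j=\dim_{\F_2}\cG_j/\cG_{j+1}$. Then $b_j\le t^j$, and $\cG_j/\cG_{2j}$ is elementary abelian. If $1-t\zeta+\rho\zeta^2<0$ for some $\zeta\in(0,1)$, then $\prod_j(1+\zeta^j)^{b_j}$ diverges.
\end{itemize}

\medskip
\begin{IEEEproof}[Proof of Theorem~\ref{thm:small}]
Let $F=\F_q(x)$. Choose distinct $a_1,\dots,a_t\in\F_\ell$, and let $T$ be the set of the other $\ell-t$ elements of $\F_\ell$. Let $\Omega$ be the maximal pro-$2$ extension of $\overline{\F}_q(x)$ which is unramified outside $a_1,\dots,a_t,\infty$. Let $K_\infty$ be the largest subextension of $\Omega/F$ in which all points of $T$ split completely and all ramification indices are at most $2$. Put $\cG=\operatorname{Gal}(K_\infty/F)$.

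We first count relations. The group $\operatorname{Gal}(\Omega/F)$ is the semidirect product of the free pro-$2$ group $\Pi$ of (F5) with the procyclic group generated by a Frobenius element $\varphi$ at one point of $T$. The group $\cG$ is obtained from it in three steps.
\begin{itemize}
\item Setting $\varphi=1$ gives the quotient of $\Pi$ by $t$ relations, which identify each free generator with its conjugate under $\varphi$.
\item The other points of $T$ contribute $\ell-t-1$ Frobenius relations.
\item The squares of the inertia generators contribute $t+1$ relations.
\end{itemize}
So $\cG$ is a pro-$2$ group with $t$ generators and at most $\rho=\ell+t$ relations.

Every element of $\F_\ell^*$ is a square in $\F_q$. Hence $K_\infty$ contains the $t$ independent square roots $\sqrt{x-a_j}$, and $\cG$ cannot be generated by fewer than $t$ elements. Since $t>2+2\sqrt{\ell+1}$, we have $t^2>4\rho$. Thus (F6) applies with $\zeta=t/(2\rho)$.

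Put $M(i)=b_1+\dots+b_i$. By the divergence in (F6) and the bound $b_j\le t^j$,
\[
0<\log(1/\zeta)\le\lambda:=\limsup_{i\to\infty}\frac{\log M(i)}i\le\log t .
\]
Let $i\to\infty$ along a sequence attaining this upper limit, and put $j=\lceil(i+1)/2\rceil$. Then
\[
M(j-1)\le M(i)^{1/2+o(1)} .
\]
Let $K_0$ and $K$ be the fixed fields of $\cG_j$ and $\cG_{i+1}$, respectively. Since $2j\ge i+1$, the extension $K/K_0$ has group $(\Z/2\Z)^m$, where
\[
m=M(i)-M(j-1)=(1-o(1))M(i).
\]
Both fields have constant field $\F_q$, because the points of $T$ split completely. The number of places of $K_0$ above $T$ is
\[
N+1=(\ell-t)2^{M(j-1)}\le\exp\big(m^{1/2+o(1)}\big).
\]
This number tends to infinity, and all these places split completely in $K$.

The extension $K/F$ is tame, with $t+1$ branch points of index at most $2$. The Hurwitz formula gives
\[
g(K)\le1+\frac{t-3}4\,[K:F]=1+\theta(N+1)2^m=(\theta+o(1))N2^m .
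\]
Lemma~\ref{lem:cover}, with $r=2$, now gives the stated rate and distance. By \eqref{eq:V}, the degrees are at most $(N+1)V=\exp(m^{1/2+o(1)})$, and $m\le\log_2n$.

Finally we compare with \eqref{eq:gvgap}. For $\ell=71$ we have $\theta=16/208$, and for $\ell=73$ we have $\theta=17/212$. In both cases $\theta\log q<0.69$. For $\ell\ge79$, put $u=\sqrt{\ell+1}$. Then
\[
\theta\log q\le\frac{2\log u}{u-2-4/u}.
\]
The right side is decreasing for $u\ge\sqrt{80}$, and it is less than $0.68$ at $u=\sqrt{80}$. Since $\log(2-1/q)>0.69$, the claim follows.
\end{IEEEproof}

\end{document}
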